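# Exponentially hard one-way functions without exponentially secure pseudo-random generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Håstad, Impagliazzo, Levin and Luby have shown that every one-way function yields a pseudo-random generator. We show that their theorem has no relativizing analogue for exponential security. There is an oracle relative to which exponentially hard one-way functions exist, while every polynomial-time generator with seed length $s$ is broken, for infinitely many $s$, with circuit size and inverse advantage $2^{O(s^{2/3}\log^{1/3}s)}$. We also show that a black-box construction of a $2^{\Omega(n)}$-secure generator from an arbitrary exponentially hard function on $n$ bits needs seed length $\Omega(n^{3/2}/\sqrt{\log n})$. The construction may make any polynomial number of adaptive calls, and its public randomness is not counted.

## 1 Introduction

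A one-way function is easy to compute and hard to invert. A pseudo-random generator stretches a random seed into a longer string that small circuits cannot tell from a uniform one. Blum and Micali [BM84] and Yao [Yao82] built generators from special one-way functions, and Håstad, Impagliazzo, Levin and Luby [HILL99] proved that any one-way function suffices. At the level of polynomial security, the two notions are therefore equivalent.

The strongest security one can ask of either object is exponential in its input length. A construction preserves this level only if it turns a function on $n$ bits into a generator with a seed of $O(n)$ bits. For one-way permutations this follows from the Goldreich–Levin theorem [GL89]. For arbitrary functions, the known seeds are much longer.

Under polynomial hardness, a series of improvements has brought the seed length to $\tilde O(n^3)$ [HRV13, VZ12, MP23]. Under exponential hardness, Holenstein [Hol06] obtained security $2^{\Omega(n)}$ with seed length $O(n^5)$, and Haitner, Harnik and Reingold [HHR06] reduced the seed to $O(n^2)$. In terms of its own seed length $s$, their generator has security $2^{\Omega(\sqrt s)}$. It has remained open whether exponentially hard one-way functions yield exponentially secure generators.

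The known lower bounds mostly concern the number of calls to the function. Gennaro, Gertner, Katz and Trevisan [GGKT05] bound the stretch obtainable per call. Holenstein and Sinha [HS12], in the work closest to ours, show that even one bit of stretch needs $\Omega(n/\log S)$ calls to a function of hardness $S$. For exponential $S$ this bound is a constant. They ask for the minimum seed length as well, and observe that a linear seed had not been excluded. Bounds involving the seed are known for restricted parallel constructions [Vio05] and for attempts to use fewer than $n$ secret bits [DHR08]. We know of no published superlinear bound for general constructions.

We answer the question about exponential security negatively for all relativizing constructions, a class that includes the constructions above.

Our first result concerns one input length. Consider a length-doubling generator with a seed of $s\ge n$ bits that makes $t\ge s$ calls to a function on $n$ bits. For $s$ up to about $n^2/\log t$, we find a function $f$ and a distinguisher $B$ with advantage
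$$t^{-O((s/n)^2)},$$
such that $f$ is exponentially hard even for circuits that can query $B$ (Theorem 6.2). Thus, with polynomially many calls, security $2^{\Omega(n)}$ requires $s=\Omega(n^{3/2}/\sqrt{\log n})$. A linear seed does not even give superpolynomial security. The calls may be adaptive, and the generator may use additional public random bits for free.

Our second result is an oracle separation (Theorem 7.1). Relative to the oracle, some function is exponentially hard for non-uniform circuits at all large input lengths. However, no polynomial-time generator has security $2^{\omega(s^{2/3}\log^{1/3}s)}$, although it may query the whole oracle at any lengths it likes.

The bounds do not match the construction of [HHR06]. The best exponent of $s$ attainable by a relativizing construction lies between $1/2$ and $2/3$, and we do not determine it. Our function has hardness about $2^{n/1000}$. We have not optimized this constant, and we say nothing about constructions that work only for a larger one.

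## 2 Definitions

Notations: logarithms are in base 2, $[t]=\{1,\ldots,t\}$, $U_m$ is a uniform $m$-bit string, and $H(\cdot\mid\cdot)$ is conditional Shannon entropy. The size of an oracle circuit counts its wires. Thus a circuit of size $S$ makes at most $S$ queries, each of length at most $S$. For large $S$ there are at most $2^{S^2}$ such circuits.

**Definition 2.1** *(Hard function)* A function $f$ on $\{0,1\}^n$ is *$S$-hard* relative to an oracle if every oracle circuit of size at most $S$ finds a preimage of $f(U_n)$ with probability less than $1/S$. A family of functions is *exponentially hard* if, for some $c>0$, it is $2^{cn}$-hard for all large $n$.

**Definition 2.2** *(Generator)* A generator $G$ maps a *public string* $r$ and a *seed* $\sigma\in\{0,1\}^s$ to a string of length $m>s$. The *advantage* of a distinguisher $D$ is
$$\Pr[D(r,G(r,\sigma))=1]-\Pr[D(r,U_m)=1],$$
where $r$ and $\sigma$ are uniform. The generator has *security* $S$ if every circuit of size at most $S$ has advantage less than $1/S$.

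The usual definition is the case where $r$ is empty.

It is enough to attack generators with $m=2s$. Indeed, the standard iteration [Gol01, Section 3.3.2] runs any generator $G$ a total of $2s$ times, with the same $r$, and gives a generator $G'$ with seed length $s$ and output length $2s$. A distinguisher for $G'$ with advantage $\epsilon$ yields one for $G$ with advantage $\epsilon/(2s)$, at the cost of at most $2s$ evaluations of $G$. This holds relative to every oracle.

We will use the following form of Jensen's inequality several times.

**Lemma 2.3** *Let $\kappa_i,c_i\ge0$, with $\sum\kappa_i\le1$ and $\sum c_i\le1$. Then $\sum\kappa_i\log(c_i/\kappa_i)\le1$. If $\sum\kappa_i=1$, the sum is at most $0$.*

**Proof** Let $q=\sum\kappa_i$. By concavity of the logarithm, the sum is at most $q\log(1/q)$. ∎

## 3 Overview and comparison with the approach of Holenstein and Sinha

An unbounded distinguisher can check whether a string $z$ is in the range of $G^f$. The difficulty is that this may help to invert $f$. An inverter may be able to build its challenge $y$ into a string $z$ that is in the range for a noticeable fraction of the possible preimages of $y$.

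The distinguisher of Holenstein and Sinha [HS12] refuses to answer in such cases. If it refuses too often, the generator must be discarding much of the entropy of its queries. They then replace $f$ by a function with a small random image, which makes the output visibly biased. We use the same dichotomy. Following Simon [Sim98], Haitner and Holenstein [HH09], and [HS12], we also judge a distinguisher by its reaction to a change of $f$ at one random point. The analysis in [HS12], however, is limited to fewer than about $n/\log n$ calls.

Our function has a small image only on a $1/(2t)$ fraction of its inputs, which we call *spoiled*. Any $k$ prescribed calls of the generator are spoiled with probability $t^{-O(k)}$. We want to choose calls so that each one, when spoiled, destroys $\Omega(n)$ bits of entropy. A seed of $s$ bits can withstand only $O(s/n)$ such losses.

We do not write down a rule for refusing. Instead, we take the best *stable* test, meaning one whose value barely moves when a given $y$ is assigned to a random input. Finding it is a linear program. If no stable test succeeds, the dual program gives a flow, as in the duality between Lipschitz functions and transportation.

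The flow defines a random walk that edits the table of $f$ until $z$ has no explanation. At some point the walk must delete a pair $(x,y)$ used by the actual computation of the generator. The capacity constraints force $x$ to have high entropy given what remains. We declare this call spoiled and repeat. Each round increases the entropy of the computation, given the data available to the test, by $\Omega(n)$.

To repeat the argument, we must know that stable tests also fail on the edited tables, even after further calls are spoiled. Spoiling reveals information about the computation, and this can make an earlier deletion detectable. We handle the problem by letting the test erase a small random part of the table, so that any particular deletion can be imitated at the cost of a factor $2t$. A deletion needs this treatment only if it hides much information about the computation. The same entropy count shows that there are $O((s/n)^2)$ such deletions.

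Finally, the distinguisher answers with a noisy bit whose bias is given by the test. Noisy oracles are familiar from lower bounds on hardness amplification [SV10]. To handle non-uniform inverters, we bound the probability of inverting many challenges at once, as in [Imp11, CGLQ20].

## 4 Spoiled functions, stable tests

In this section and the next, $n_0$ is sufficiently large and
$$n_0\le s\le t,\qquad n_0\ge100\log t,\qquad p=\frac1{2t}.$$
We fix a nonempty set $\mathcal L\subseteq\{n_0,\ldots,t\}$ of input lengths.

For $n\in\mathcal L$, a *block* is the set of all $2n$-bit strings with a given prefix of length $\lfloor n/10\rfloor$. A *pool* $P$ contains exactly one string from each block, for every $n\in\mathcal L$. A *table* $g$ assigns to each $x\in\{0,1\}^n$, $n\in\mathcal L$, either a $2n$-bit string or the symbol $\bot$. The function $f$ is drawn as follows.

---

Choose a uniform pool $P$. Then do the following independently for each $n\in\mathcal L$ and $x\in\{0,1\}^n$.

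With probability $1-p$, choose a uniform $y\in\{0,1\}^{2n}$ and set $f(x)=g(x)=y$.

Otherwise $x$ is *spoiled*. Set $g(x)=\bot$, and let $f(x)$ be a uniform $2n$-bit element of $P$.

---

We fix an oracle generator $G$ with seed length $s$ and output length $2s$ that makes at most $t$ queries, all with lengths in $\mathcal L$. By adding dummy queries, we assume that it always makes exactly $t$ distinct ones.

A *transcript*
$$e=(r,\sigma,(x_1,y_1),\ldots,(x_t,y_t))$$
is a run of $G$ with arbitrary answers $y_j\in\{0,1\}^{2|x_j|}$. It is *regular* if its answers lie in distinct blocks. For $J\subseteq[t]$, let $\ell(e,J)=\sum_{j\in J}|x_j|$.

A *state* is a tuple $\omega=(r,z,g,P)$ with $z\in\{0,1\}^{2s}$. There are finitely many states. The *real state* is obtained by drawing $(P,g,f)$ as above and setting $z=G^f(r,\sigma)$ for uniform $r$ and $\sigma$.

**Definition 4.1** A transcript $e$ *$J$-fits* $\omega=(r,z,g,P)$ if it has public string $r$ and output $z$, and
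$$y_j\in P\ \text{ for } j\in J,\qquad g(x_j)=y_j\ \text{ for } j\notin J.$$
A state is *explained* if there are $e$ and $J$ such that $e$ $J$-fits it and $\ell(e,J)\le2s$.

**Lemma 4.2** *Fix $r$, $g$ and $P$.*

1. *For every $J$ and $\ell$, at most $2^{s+\ell/10}$ transcripts $e$ with $\ell(e,J)\le\ell$ $J$-fit a state of the form $(r,z,g,P)$.*
2. *The state $(r,z,g,P)$ is explained for at most a $2^{-s/2}$ fraction of the strings $z$.*

**Proof** Run $G$ on a uniform seed. Answer the calls in $J$ by uniform pool elements of the proper length and the other calls by $g$, aborting on $\bot$. Each transcript in (1) appears with probability at least $2^{-s-\ell/10}$, which proves (1).

In (2), only sets with $|J|\le2s/n_0$ matter. There are at most $(t+1)^{2s/n_0}\le2^{0.3s}$ of them, and each explains at most $2^{1.2s}$ strings. ∎

We write $\omega[x\mapsto y]$ for the state obtained by setting $g(x)=y$, and $\omega-x$ for $\omega[x\mapsto\bot]$. When $g(x)=\bot$, we also write $\omega+(x,y)$ for $\omega[x\mapsto y]$.

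A *bundle* is a pair $\beta=(\omega,y)$ with $y\in\{0,1\}^{2n}$ for some $n=n(\beta)\in\mathcal L$. Its *edges* join $\omega$ to the states $\omega+(x,y)$, for all $x\in\{0,1\}^n$ with $g(x)=\bot$. Each edge belongs to exactly one bundle.

**Definition 4.3** A *test* is a nonnegative function $F$ on states that vanishes on all unexplained states. Its *sensitivity* is
$$\operatorname{sens}(F)=\max_{\beta=(\omega,y)}\ 2^{n/10}\cdot2^{-n}\sum_{x\in\{0,1\}^n:\ g(x)=\bot}\bigl|F(\omega+(x,y))-F(\omega)\bigr|,$$
where $n=n(\beta)$. For $\lambda\ge1$, let $\|F\|_\lambda=\max\{\max F,\ \lambda\operatorname{sens}(F)\}$. The test is *stable* if $\|F\|_1\le1$.

The *thinning* $\tilde\omega$ of a state $\omega$ is obtained by replacing each entry of its table by $\bot$, independently with probability $p$. We put $\tilde F(\omega)=\mathbb E\,F(\tilde\omega)$.

**Lemma 4.4** *Let $F$ be a test.*

1. *$\tilde F$ is a test, and $\|\tilde F\|_\lambda\le\|F\|_\lambda$.*
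2. *$\tilde F(\omega)\ge p\,\tilde F(\omega-x)$ for all $\omega$ and $x$.*
3. *If $F$ is stable, then for all $\omega$, $n\in\mathcal L$ and $y\in\{0,1\}^{2n}\cup\{\bot\}$,*
$$\mathbb E_{x\in\{0,1\}^n}\bigl|\tilde F(\omega[x\mapsto y])-\tilde F(\omega)\bigr|\le2^{-n/20}.$$

**Proof** Thinning an unexplained state leaves it unexplained. If $g(x)=\bot$, then
$$\tilde F(\omega+(x,y))-\tilde F(\omega)=(1-p)\,\mathbb E\bigl[F(\tilde\omega+(x,y))-F(\tilde\omega)\bigr].$$
These two facts give (1).

Let $\xi_x$ indicate that the thinning erases entry $x$. Then $\tilde F(\omega-x)=\mathbb E[F(\tilde\omega)\mid\xi_x=1]$, which gives (2). It also gives
$$\tilde F(\omega-x)-\tilde F(\omega)=p^{-1}\,\mathbb E[F(\tilde\omega)(\xi_x-p)].$$
The variables $\xi_x-p$ are orthogonal and have variance at most $p$. If $F$ is stable, Bessel's inequality shows that the squares of these differences sum to at most $1/p$. Hence their average absolute value over $x\in\{0,1\}^n$ is at most $(p2^n)^{-1/2}$.

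For $y\ne\bot$ we have, in addition,
$$\bigl|\tilde F(\omega[x\mapsto y])-\tilde F(\omega-x)\bigr|\le p^{-1}\,\mathbb E\bigl[\xi_x\,|F(\tilde\omega[x\mapsto y])-F(\tilde\omega)|\bigr].$$
The average of the right side over $x$ is at most $p^{-1}2^{-n/10}$. Since $t\le2^{n/100}$, the two bounds sum to at most $2^{-n/20}$. ∎

Our goal is a lower bound on
$$\epsilon=\max_{F\text{ stable}}\ \mathbb E\,\tilde F(\text{real state}).$$

For a regular transcript $e$ and $I\subseteq[t]$, let $\omega^{e,I}$ be the result of spoiling the calls in $I$. That is, for each $i\in I$, we set $g(x_i)=\bot$ and make $y_i$ the pool element of its block. This operation commutes with thinning. If $e$ $J$-fits $\omega$, then by regularity it $(J\cup I)$-fits $\omega^{e,I}$.

**Definition 4.5** A *configuration* with parameters $(J,\ell,\alpha,\lambda)$ is a distribution $\nu$ on pairs $(e,\omega)$ with the following properties.

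1. Always, $e$ is regular, $e$ $J$-fits $\omega$, and $\ell(e,J)=\ell$.
2. For every $I\subseteq[t]\setminus J$ and every test $F$,
$$\mathbb E_\nu\,\tilde F(\omega^{e,I})\le\alpha\,p^{-|I|}\,\|F\|_\lambda .$$

For any distribution $\nu$ on pairs, we write $h(\nu)=H(e\mid\omega)$. By Lemma 4.2, a configuration satisfies
$$h(\nu)\le s+\ell/10.\tag{1}$$

**Lemma 4.6** *There is a configuration with parameters $(\emptyset,0,3\epsilon,1)$.*

**Proof** Let $\nu$ be the distribution of the transcript and the real state, conditioned on the event that no call is spoiled and the transcript is regular. This event has probability at least
$$(1-p)^t\bigl(1-t^22^{-\lfloor n_0/10\rfloor}\bigr)\ge1/3.$$

Fix a regular $e$. Let $A_I$ be the event that the transcript is $e$ and the spoiled calls are exactly those in $I$. For a call of length $n$, put $a=\lfloor n/10\rfloor$. If the call is outside $I$, it contributes a factor $(1-p)2^{-2n}$ to $\Pr[A_I]$. If it is in $I$, it contributes
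$$p\cdot2^{-(2n-a)}\cdot2^{-a}=p\,2^{-2n}.$$
The factors multiply because the queries are distinct and so are the blocks. Thus $\Pr[A_\emptyset]\le p^{-|I|}\Pr[A_I]$.

Given $A_I$, the table is prescribed at the $t$ queries, and the pool is prescribed in the blocks of the $y_i$ with $i\in I$. The rest of the table and pool has its original distribution. This is exactly the distribution of $\omega^{e,I}$ given $A_\emptyset$. Summing over $e$, we get
$$\mathbb E_\nu\,\tilde F(\omega^{e,I})\le3p^{-|I|}\,\mathbb E\,\tilde F(\text{real state})\le3\epsilon\,p^{-|I|}\|F\|_1.$$
∎

## 5 Analysis of one round of spoiling

Fix a real number $d>0$ and a configuration $\nu$ whose parameters satisfy
$$\ell\le2s,\qquad\alpha\le\frac1{8t},\qquad1\le\lambda\le2^{n_0/10}.\tag{2}$$
We build a configuration with one more spoiled call and much larger entropy.

*Step 1.* Draw $(e,\omega)$ from $\nu$, thin $\omega$, and condition on $e$ still $J$-fitting $\tilde\omega$. Let $\nu_1$ be the resulting distribution of $(e,\tilde\omega)$.

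*Step 2.* By duality, obtain a flow that carries almost all of $\nu_1$ to unexplained states.

*Step 3.* Follow the flow until it is about to delete a call of $e$.

*Step 4.* Condition on a suitable type of outcome, and spoil that call.

**Lemma 5.1** *(Analysis of Step 1.) We have $h(\nu_1)\ge h(\nu)-1$. Moreover, for every $I\subseteq[t]\setminus J$ and every test $F$,*
$$\mathbb E_{\nu_1}F(\omega^{e,I})\le2\alpha\,p^{-|I|}\|F\|_\lambda.\tag{3}$$

**Proof** For each $(e,\omega)$, the conditioning event has the same probability $q=(1-p)^{t-|J|}\ge1/2$. Inequality (3) follows because $F\ge0$ and thinning commutes with spoiling. Also, the conditioning leaves the distribution of $(e,\omega)$ unchanged.

Let $Z(\omega,\tilde\omega)$ be the sum of $\nu(e\mid\omega)$ over the transcripts that $J$-fit $\tilde\omega$. If $(\omega,\tilde\omega)$ has probability $c$ before conditioning, it has probability $\kappa=cZ/q$ afterwards. Given this pair, a surviving $e$ has probability $\nu(e\mid\omega)/Z$. By Lemma 2.3,
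$$h(\nu_1)\ge H(e\mid\omega,\tilde\omega)=h(\nu)+\log q+\sum\kappa\log(\kappa/c)\ge h(\nu)-1.$$
∎

For numbers $\phi(\omega\to\omega')$ on directed edges, let $\operatorname{in}(\omega)$ and $\operatorname{out}(\omega)$ be the totals entering and leaving $\omega$.

**Lemma 5.2** *(Analysis of Step 2.) There are nonnegative numbers $\phi(\omega\to\omega')$ for directed edges, $c_\beta$ for bundles, and $w(\omega)$ for explained states, such that*
$$m(\omega):=w(\omega)+\operatorname{out}(\omega)\ \ge\ \nu_1(\omega)+\operatorname{in}(\omega)\quad\text{for every explained }\omega,\tag{4}$$
$$\phi(\omega\to\omega')+\phi(\omega'\to\omega)\le2^{-n(\beta)}c_\beta\quad\text{for every edge }\{\omega,\omega'\}\text{ of }\beta,\tag{5}$$
$$\sum_\omega w(\omega)+\lambda^{-1}\sum_\beta2^{-n(\beta)/10}c_\beta\le2\alpha.\tag{6}$$

**Proof** Consider the linear program with a variable $F(\omega)\ge0$ for each explained state and a variable $\Delta_a\ge0$ for each edge $a$. We put $F=0$ on unexplained states. The objective is to maximize $\sum\nu_1(\omega)F(\omega)$, subject to the following constraints:

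- $F(\omega)\le1$, for each explained $\omega$;
- $F(\omega)-F(\omega')\le\Delta_a$, for both orientations of each edge $a=\{\omega,\omega'\}$;
- $2^{-n(\beta)}\sum_{a\in\beta}\Delta_a\le\lambda^{-1}2^{-n(\beta)/10}$, for each bundle $\beta$.

The program is feasible, and every feasible $F$ is a test with $\|F\|_\lambda\le1$. By (3) with $I=\emptyset$, the optimum is at most $2\alpha$.

Take an optimal dual solution, with multipliers $w$, $\phi$ and $c$ for the three groups of constraints. The dual constraints are (4) and (5), and the dual objective is the left side of (6). ∎

Step 3 is the following walk.

---

Draw $(e,\omega_0)$ from $\nu_1$ and start at $\omega_0$. The transcript $e$ stays fixed.

At a state $\omega$, *quit* with probability $w(\omega)/m(\omega)$, and select the edge $\omega\to\omega'$ with probability $\phi(\omega\to\omega')/m(\omega)$.

If the selected edge deletes a pair $(x_j,y_j)$ of $e$ with $j\notin J$, stop at $\omega$ with a *hit*. Otherwise *move* to $\omega'$ and continue.

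Let $\omega_*$ be the state at which the walk ends.

---

The transcript $J$-fits every visited state, so these states are explained. Let $\mu(e,\omega)$ be the sum, over $i\ge0$, of the probability that the transcript is $e$ and the walk is at $\omega$ after $i$ moves.

By (4) and induction on $k$, the expected number of visits to $\omega$ within the first $k$ moves is at most $\nu_1(\omega)+\operatorname{in}(\omega)\le m(\omega)$. Hence $\sum_e\mu(e,\omega)\le m(\omega)$, and the walk has finite expected length. Define
$$\pi(e\mid\omega)=\frac{\mu(e,\omega)}{m(\omega)},\qquad u(e,\omega)=\log\frac1{\pi(e\mid\omega)},$$
with $\pi=0$ at states that are never visited. Then $\sum_e\pi(e\mid\omega)\le1$. The expected number of selections of $\omega\to\omega'$ with transcript $e$ is $\pi(e\mid\omega)\phi(\omega\to\omega')$.

A move $\omega\to\omega'$ is *steep* if it deletes a pair and
$$\pi(e\mid\omega)>2^{d+3}\,\pi(e\mid\omega').$$
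Let $b$ be the number of steep moves in the walk.

**Lemma 5.3** *(Analysis of Step 3.) The walk ends with a hit with probability at least $3/4$, and*
$$\mathbb E\bigl[(u(e,\omega_*)-(d+1)b)\cdot\mathbf 1_{\rm hit}\bigr]\ge h(\nu)-4.$$

**Proof** The probability of quitting at $\omega$ with transcript $e$ is $\pi(e\mid\omega)w(\omega)$. By (6), the total probability of quitting is at most $2\alpha\le1/4$. By Lemmas 4.2 and 2.3,
$$\mathbb E[u(e,\omega_*)\mathbf 1_{\rm quit}]=\sum_\omega w(\omega)\sum_e\pi(e\mid\omega)\log\frac1{\pi(e\mid\omega)}\le2\alpha(1.2s+1)\le1.\tag{7}$$
Lemma 2.3, applied to $\nu_1(e,\omega)$ and $\nu_1(\omega)\pi(e\mid\omega)$, also gives
$$\mathbb E\,u(e,\omega_0)\ge h(\nu_1)\ge h(\nu)-1.$$

A move $\omega\to\omega'$ changes $u$ by $\log R$, where $R=\pi(e\mid\omega)/\pi(e\mid\omega')$. We always have $\log R\ge(1-1/R)/\ln2$. For a steep move, the left side exceeds the right side by at least $d+1$.

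Let $N=\sum_{e,\omega}\mu(e,\omega)$. The expected number of moves is $N-1$. On the other hand, by (4),
$$\mathbb E\sum_{\rm moves}\frac1R\ \le\ \sum_{e,\omega'}\operatorname{in}(\omega')\,\pi(e\mid\omega')\ \le\ N.$$
Therefore $\mathbb E\sum_{\rm moves}(1-1/R)\ge-1$. Summing the changes of $u$ along the walk gives
$$\mathbb E\,u(e,\omega_*)\ge h(\nu)-3+(d+1)\,\mathbb E\,b.$$
Subtracting (7) and using $b\ge0$ completes the proof. ∎

The *type* of a walk that ends with a hit is $C=(j,n,b)$. Here $j$ is the index of the call that is hit, $n=|x_j|$, and $b$ is the number of steep moves. Put $\theta_C=t^{-2}2^{-b-1}$, so that $\sum_C\theta_C\le1$. Let $\nu_C$ be the distribution of $(e,\omega_*^{e,\{j\}})$ given that the type is $C$.

**Lemma 5.4** *(Analysis of Step 4: entropy.) There is a type $C=(j,n,b)$ with $\Pr[C]\ge\theta_C/t$ and*
$$h(\nu_C)\ge h(\nu)+0.7n+db.$$

**Proof** Let $\beta=(\omega_*-x_j,\,y_j)$ be the bundle in which the hit occurs, and let $H_C$ be the entropy of $e$ given $\beta$, conditioned on type $C$. The state $\omega_*^{e,\{j\}}$ is determined by $\beta$. Together with Lemma 4.2, this gives
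$$H_C\le h(\nu_C)\le s+(\ell+n)/10\le2t.$$

Put $\hat c_\beta=2^{-n(\beta)/5}c_\beta$. By (2) and (6), $\sum_\beta\hat c_\beta\le1$. Since $e$ is regular, $e$ and $\beta$ determine $j$, and hence they determine $\omega_*$ and the selected edge. By (5), the probability that the transcript is $e$ and the hit occurs in $\beta$ is at most
$$\pi(e\mid\omega_*)\,2^{-n}c_\beta=2^{-u(e,\omega_*)-0.8n}\,\hat c_\beta.$$
Let $\kappa(C,\beta)$ be the probability of type $C$ and bundle $\beta$. It follows that
$$\log\frac1{\Pr[e\mid C,\beta]}\ \ge\ u(e,\omega_*)+0.8n-(2\log t+b+1)-\log\frac{\theta_C\,\hat c_\beta}{\kappa(C,\beta)}.$$

Multiply by $\mathbf 1_{\rm hit}$ and take expectations. By Lemma 2.3, the last logarithm contributes at most $1$. Writing $Y_C=H_C-h(\nu)-0.8n-db$, and using Lemma 5.3 and $h(\nu)\ge0$, we obtain
$$\sum_C\Pr[C]\,Y_C\ge-2\log t-6.$$

The types with $\Pr[C]<\theta_C/t$ have total probability at most $1/t$. Since $Y_C\le2t$, they contribute at most $2$ to this sum. The other types have total probability at least $1/2$, so one of them satisfies
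$$Y_C\ge-4\log t-16\ge-n/10.$$
∎

**Lemma 5.5** *(Analysis of Step 4: tests.) For the type $C=(j,n,b)$ in Lemma 5.4, $\nu_C$ is a configuration with parameters*
$$\bigl(J\cup\{j\},\ \ell+n,\ (4t)^{b+4}\alpha,\ 2^d\lambda\bigr).$$

**Proof** Property 1 of Definition 4.5 holds by construction. For property 2, fix $I\subseteq[t]\setminus(J\cup\{j\})$ and a test $F$ with $\|F\|_{2^d\lambda}\le1$. Let $I'=I\cup\{j\}$ and $\Phi(e,\omega)=\tilde F(\omega^{e,I'})$. We follow $\Phi$ along the unconditioned walk.

A steep move $\omega\to\omega'$ erases one entry, so Lemma 4.4(2) gives $p\,\Phi(e,\omega')\le\Phi(e,\omega)$. Thus every walk with $b$ steep moves satisfies
$$p^b\,\Phi(e,\omega_*)\le\Phi(e,\omega_0)+\sum_{\text{non-steep moves }\omega\to\omega'}|\Phi(e,\omega')-\Phi(e,\omega)|.\tag{8}$$
By (3), applied to the test $\tilde F$, the first term on the right has expectation at most $4t\alpha p^{-|I|}$.

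For the sum, consider a bundle $\beta=(\omega,y)$ and its edge to $\omega+(x,y)$. By (5) and the definition of steepness, the expected number of non-steep moves with transcript $e$ along this edge, in both directions together, is at most
$$2^{d+3}\,\pi(e\mid\omega)\,2^{-n(\beta)}c_\beta.$$
This bound does not depend on $x$.

If $\pi(e\mid\omega)>0$, then $e$ $J$-fits $\omega$, so $x$ differs from all $x_i$ with $i\in I'$. Consequently $(\omega+(x,y))^{e,I'}=\omega^{e,I'}+(x,y)$. The sensitivity of $\tilde F$ at the bundle $(\omega^{e,I'},y)$ now gives
$$2^{-n(\beta)}\sum_x|\Phi(e,\omega+(x,y))-\Phi(e,\omega)|\le\frac{2^{-n(\beta)/10}}{2^d\lambda}.$$
Summing over $e$ and $\beta$ and using (6), we see that the sum in (8) has expectation at most $16\alpha$.

The right side of (8) is nonnegative, so conditioning on $C$ multiplies its expectation by at most $t/\theta_C=t^32^{b+1}$. Therefore
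$$\mathbb E_{\nu_C}\tilde F(\omega^{e,I})=\mathbb E[\Phi(e,\omega_*)\mid C]\le t^32^{b+1}(2t)^b(4t+16)\,\alpha p^{-|I|}\le(4t)^{b+4}\alpha p^{-|I|}.$$
∎

Repeating the four steps gives the test we need.

**Lemma 5.6** *There is a stable test $F$ with $\mathbb E\,\tilde F(\text{real state})\ge(4t)^{-30(s/n_0)^2}$.*

**Proof** Let $K=s/n_0\ge1$ and $d=n_0/(20K)$. Suppose that $\epsilon<(4t)^{-30K^2}$. Start with the configuration of Lemma 4.6, and apply Lemmas 5.4 and 5.5 as long as (2) holds.

Suppose that $k\ge0$ rounds have been completed, and let $\bar b$ be the sum of the numbers $b$ in the chosen types. The current configuration has
$$\ell\ge kn_0,\qquad\alpha=3\epsilon(4t)^{\bar b+4k},\qquad\lambda=2^{kd},$$
and its entropy is at least $0.7\ell+d\bar b$. By (1), $0.6\ell+d\bar b\le s$. Hence
$$\ell\le2s,\qquad k\le2K,\qquad\bar b\le20K^2.$$
It follows that $\lambda\le2^{n_0/10}$ and $\alpha\le3\epsilon(4t)^{28K^2}\le1/(8t)$.

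So (2) holds again, and another round is always possible. This contradicts $k\le2K$. ∎

## 6 A lower bound on the seed length

We first show that noisy access to a thinned stable test does not help to invert $f$. In this section and the next, $S=2^{\lfloor n/1000\rfloor}$.

**Lemma 6.1** *Let $n$ be sufficiently large. Draw $(P,g,f)$ as in Section 4 for the single length $n$, with any spoiling probability. For $v$ in a finite set, let $F_v(g,P)\in[0,1]$ satisfy*
$$\mathbb E_x\bigl|F_v(g[x\mapsto y],P)-F_v(g,P)\bigr|\le\eta:=2^{-n/20}\tag{9}$$
*for all $g$, $P$ and $y\in\{0,1\}^{2n}\cup\{\bot\}$. Given $(P,g,f)$, let the bits $B(v)$ be independent, with means $(1+F_v(g,P))/3$.*

*Let $A$ be a deterministic algorithm that makes at most $S$ queries to $f$ and $B$. Then, with probability at least $1-2^{-S^3}$, $A$ inverts $f(x)$ for less than a $1/S$ fraction of the inputs $x$.*

**Proof** We let $A$ query $f$ at its own output, so that it makes at most $Q=S+1$ queries. Put $M=S^3$, $\delta=1/(MQ)$ and $a=\lfloor n/10\rfloor$. We omit the argument $P$ of $F_v$. Let BAD be the event that $A$ succeeds on at least a $1/S$ fraction of the inputs.

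Choose independent uniform $x_1,\ldots,x_M$, and let $y_i=f(x_i)$. By *run $i$* we mean the run of $A$ on $y_i$. Obtain $(g',f')$ from $(g,f)$ by redrawing the entries at $x_1,\ldots,x_M$, with the same pool, and put $g_i=g'[x_i\mapsto g(x_i)]$. Let $W$ be the event that the $x_i$ are distinct and, for every $i$:

- run $i$ succeeds;
- run $i$ does not query $f$ at any $x_j$ with $j\ne i$;
- every query $v$ of run $i$ to $B$ satisfies $|F_v(g)-F_v(g_i)|\le\delta$.

*A lower bound on $\Pr[W]$.* Fix $(P,g,f,B)$ in BAD. All runs succeed with probability at least $S^{-M}$. Given this, the $x_i$ are independent, and each takes any particular value with probability at most $S2^{-n}$. Run $i$ is determined by $x_i$. So a collision or a forbidden query to $f$ has probability at most $M^2(Q+1)S2^{-n}$.

For distinct points, $g_i$ is obtained from $g$ by overwriting the entries at the $x_j$, $j\ne i$, one at a time. By (9), these overwrites change $F_v$ by at most $MS\eta$ in expectation, for each query $v$ of run $i$. By Markov's inequality, the third condition adds at most $MQ\cdot MS\eta/\delta=O(S^{12}\eta)$ to the failure probability. Both error terms tend to $0$, so
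$$\Pr[W]\ge\tfrac12S^{-M}\Pr[\mathrm{BAD}].\tag{10}$$

*Changing the oracles.* For distinct $x_i$, we can generate the same experiment in the opposite order. First draw $(P,g',f')$, and then draw fresh entries $(g(x_i),y_i)$ to obtain $(g,f)$. Let $B'$ consist of independent bits with means $(1+F_v(g'))/3$.

Call a query of run $i$ *critical* in either of the following cases:

- it is a function query $x$ with $x=x_i$ or $f'(x)=y_i$;
- it is a bit query $v$ with $|F_v(g_i)-F_v(g')|>\delta$.

On $W$, every run reaches a critical query, because it finds a preimage. Before that query, its function answers agree with $f'$, and its bit queries satisfy $|F_v(g)-F_v(g')|\le2\delta$.

Fix everything except $B$ and $B'$, and record the $M$ runs up to, but not including, the answers to their first critical queries. Distinct records are disjoint events, and each fixes at most $MQ$ bits. All means lie in $[1/3,2/3]$. Thus a record that occurs on $W$ is at most $(1+2\delta)^{MQ}\le8$ times as likely with oracles $(f,B)$ as with $(f',B')$. Hence
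$$\Pr[W]\le8\Pr[W'],$$
where $W'$ is the event that all runs reach a critical query with oracles $(f',B')$. In bounding $\Pr[W']$ we use the second order of generation and no longer require distinct $x_i$.

*An upper bound on $\Pr[W']$.* On $W'$, at least $k=\lceil M/3\rceil$ indices $i$ fall under the same one of the following cases.

*Case 1:* Run $i$ queries $x_i$ or makes a critical bit query. With the new oracles, the runs do not depend on $x_1,\ldots,x_M$. Given everything else, these events are independent, and by (9) each has probability at most $Q(2^{-n}+\eta/\delta)$.

*Case 2:* The string $y_i$ is a value of $g'$, or it shares a block with an earlier $y_j$. Given $g'$ and $y_1,\ldots,y_{i-1}$, the block of $y_i$ is uniform. If that block is new, then $y_i$ is uniform in it. So this case has conditional probability at most $M2^{-a}+2^{-n}$.

*Case 3:* Case 2 does not hold, and run $i$ queries a spoiled $x$ with $f'(x)=y_i$. Such indices have distinct $y_i$, so they give distinct points $x$. Given $P$, $g'$, $B'$ and the $y_i$, the values of $f'$ at spoiled points are independent and uniform in $P$. The runs read at most $MQ$ of them. The probability that $k$ of those lie in $\{y_1,\ldots,y_M\}$ is at most
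$$\binom{MQ}k(M2^{-a})^k\le(9QM2^{-a})^k.$$

The three quantities $Q(2^{-n}+\eta/\delta)$, $M2^{-a}+2^{-n}$ and $9QM2^{-a}$ are all at most $2^{-n/25}$. Hence $\Pr[W']\le3\cdot2^M2^{-nM/75}$. By (10),
$$\Pr[\mathrm{BAD}]\le48\,\bigl(2S\,2^{-n/75}\bigr)^M\le2^{-M}.$$
∎

We can now define the distinguisher.

---

Let $F$ be the test from Lemma 5.6, and draw $(P,g,f)$.

Independently for each $(r,z)$, set $B(r,z)=1$ with probability $\bigl(1+\tilde F(r,z,g,P)\bigr)/3$, and $B(r,z)=0$ otherwise.

---

Let $\epsilon_0=(4t)^{-30(s/n_0)^2}$, and suppose that $\epsilon_0\ge2^{-0.3s}$. By Lemmas 5.6 and 4.2(2), the expected advantage of $B$ against $G^f$ is at least $(\epsilon_0-2^{-s/2})/3\ge\epsilon_0/6$. An advantage is at most $1$, so
$$\Pr\bigl[B\text{ has advantage at least }\epsilon_0/12\text{ against }G^f\bigr]\ge\epsilon_0/12.\tag{11}$$

**Theorem 6.2** *Let $n$ be sufficiently large, $n\le s\le t\le2^{n/100}$, and $s\le n^2/(100\log(4t))$. Let $G$ be an oracle generator with seed length $s$, output length $2s$ and a public string of any length. Suppose that $G$ makes at most $t$ queries to a function from $\{0,1\}^n$ to $\{0,1\}^{2n}$. Then there are such a function $f$ and a Boolean function $B$ with the following properties.*

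1. *$f$ is $2^{\lfloor n/1000\rfloor}$-hard relative to $(f,B)$.*
2. *$B$ has advantage at least $\frac1{12}(4t)^{-30(s/n)^2}$ against $G^f$.*

**Proof** Take $n_0=n$ and $\mathcal L=\{n\}$. The bound on $s$ gives $\epsilon_0\ge2^{-0.3s}$. By (11), property 2 holds with probability at least $2^{-n^2}$.

By Lemma 4.4(3), Lemma 6.1 applies. A union bound over circuits shows that property 1 fails with probability at most $2^{S^2-S^3}<2^{-n^2}$. So some outcome has both properties. ∎

A black-box construction must be secure relative to every oracle for which $f$ is hard. Suppose that it makes polynomially many calls, so that we can take $t=n^{O(1)}$. If $s=O(n)$, the advantage in the theorem is inverse polynomial. If $s=o(n^{3/2}/\sqrt{\log n})$, it is $2^{-o(n)}$. By the iteration recalled in Section 2, both conclusions extend to generators of any stretch.

## 7 An oracle with no exponentially secure generator

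We attack the polynomial-time generators one at a time. Each distinguisher has to be stable only for the long inputs of $f$. We protect the short inputs by making the queries to the distinguisher too long for the circuits that attack them.

Let $G_1,G_2,\ldots$ list all clocked polynomial-time oracle generators with output length twice the seed length, each appearing infinitely often. Stage $i$ attacks $G_i$ at a seed length $s_i$. Let $t_i=s_i^{c_i}$ bound its running time and the combined length of its public string and output, where $c_i$ depends only on the generator. Put
$$n_i=\bigl\lceil s_i^{2/3}(\log t_i)^{1/3}\bigr\rceil,\qquad\epsilon_i=(4t_i)^{-30(s_i/n_i)^2}\ge2^{-60n_i}.$$
We choose $s_i$ so large that Sections 4–6 apply with $n_0=n_i$, and
$$100\log t_i\le n_i,\qquad60n_i\le0.3s_i,\qquad n_i>2t_{i-1}\quad(\text{with }t_0=0).$$

The oracle $\mathcal O=(f,B)$ is drawn in increasing order of the input lengths of $f$.

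---

At a length $n$ outside all intervals $[n_i,t_i]$, let $f$ be a uniform function from $n$ bits to $2n$ bits.

*Stage $i$.* Hard-wire into $G_i$, at seed length $s_i$, everything drawn so far. Apply the construction of Section 6 with $n_0=n_i$, $s=s_i$, $t=t_i$ and $\mathcal L=\{n_i,\ldots,t_i\}$. This defines $f$ at these lengths and a bit for each $(r,z)$. Store that bit in $B$ at the string obtained by padding $(r,z)$ to length $2^{n_i}$.

All other values of $B$ are $0$.

---

Since $2^{n_i}>t_i$, the generator attacked in stage $i$ cannot query the bits of this or any later stage. The construction is therefore well defined.

**Theorem 7.1** *There is an oracle $\mathcal O$ relative to which the following hold.*

1. *Some polynomial-time computable function is $2^{\lfloor n/1000\rfloor}$-hard for all sufficiently large $n$.*
2. *For every polynomial-time generator $G$ there is a constant $c$ such that, for infinitely many seed lengths $s$, some circuit of size at most $2^{c\tau}$ has advantage at least $2^{-c\tau}$ against $G$, where $\tau=s^{2/3}(\log s)^{1/3}$.*

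**Proof** Let $\mathrm{BAD}_n$ be the event that $f$ is not $S$-hard at length $n$ relative to $\mathcal O$. A circuit of size $S$ cannot query the bits of a stage with $n_i>n$.

Condition on the pools, tables and function values at all lengths other than $n$, and on the bits of all stages with $t_i<n$. These data are independent of the choices made at length $n$. If $n\in[n_i,t_i]$ for some $i$, they determine the test of stage $i$, and Lemma 4.4(3) gives (9) for the bits of that stage. Otherwise, no further random bits of $B$ are accessible. In both cases, Lemma 6.1 and a union bound give, for large $n$,
$$\Pr[\mathrm{BAD}_n]\le2^{S^2-S^3}.\tag{12}$$

Let $E_i$ be the event that the bits of stage $i$ have advantage at least $\epsilon_i/12$ against $G_i$ at seed length $s_i$. This event is determined by the end of stage $i$. By (11), whatever was drawn before that stage, its conditional probability is at least $\epsilon_i/12\ge2^{-61n_i}$.

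Define a second distribution $\Pr^*$ by the same procedure, except that each stage $i$ is drawn conditioned on $E_i$, given the past. This multiplies the probability of each outcome of that stage by at most $2^{61n_i}$.

For large $n$, the event $\mathrm{BAD}_n$ is determined before the first stage with $n_i>S$. The numbers $n_i$ at least double from one stage to the next, so those not exceeding $S$ sum to at most $2S$. By (12),
$${\Pr}^*[\mathrm{BAD}_n]\le2^{122S+S^2-S^3}.$$
These bounds have a finite sum over $n$. By the Borel–Cantelli lemma, there is an oracle for which every $E_i$ holds and only finitely many $\mathrm{BAD}_n$ occur. This gives (1).

The distinguisher of stage $i$ pads its input and queries $B$ once. It has size $O(2^{n_i})$ and advantage at least $2^{-61n_i}$. Along the infinitely many stages devoted to a fixed generator, $n_i=O(s_i^{2/3}\log^{1/3}s_i)$. This proves (2) for length-doubling generators, and the iteration in Section 2 extends it to all generators. ∎

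Two further consequences follow from standard relativizing constructions. A pseudo-random function gives a generator whose seed is the key. An exponentially hard one-to-one function gives an exponentially secure generator, by hashing its output and appending $\Omega(n)$ hard-core bits [GL89, HILL99]. Thus, relative to $\mathcal O$, there are no exponentially secure pseudo-random functions and no exponentially hard one-to-one one-way functions.
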